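\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thrm}{Theorem}
\newtheorem{prpstn}{Proposition}
\newtheorem{crllr}{Corollary}
\newtheorem{lmm}{Lemma}
\theoremstyle{definition}
\newtheorem{dfntn}{Definition}
\theoremstyle{remark}
\newtheorem{xmpl}{Example}
\newtheorem{rmrk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\Leb}{\mathrm{L}}
\newcommand{\ueq}{u_2^{\mathrm{eq}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{Span}

\begin{document}

\title[A second-order condition for local controllability]{A necessary and sufficient second-order condition for local controllability of a class of systems with two scalar controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
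We study control-affine systems with two scalar controls, one of whose control vector fields is zero at the equilibrium. We give a rank condition on Lie brackets that is necessary and sufficient for small-time local controllability with a square-root cost, for any prescribed range of the second control. From it we derive the exact amplitude at which the second control neutralizes the first bad bracket, and obstructions for the quadratic brackets of every length. We also show that no criterion of finite order exists once the cost is unrestricted: there is a locally controllable polynomial system whose controllability is destroyed by perturbations of arbitrarily high order. This answers a question of Agrachev in the negative.
\end{abstract}

\maketitle

\section{Introduction}

A control system is small-time locally controllable at an equilibrium if nearby states can be joined to one another quickly, with controls close to the reference one. The Kalman rank condition tells exactly when the linear terms of the system achieve this. For the higher-order terms there are sufficient conditions \cite{Su83,Su87,BM26} and necessary conditions \cite{Su83,BM18,BM22,Gh2,BM26} in terms of Lie brackets, and they do not match. Agrachev \cite{Ag99} asked whether the local controllability of an analytic system is always guaranteed by some finite Taylor expansion of its vector fields.

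We address these questions for the systems
\begin{equation}\label{eq:sys}
\dot z=f_0(z)+u_1f_1(z)+u_2f_2(z),\qquad z\in\R^n,
\end{equation}
whose vector fields are real analytic near the origin and satisfy
\begin{equation}\label{eq:hyp}
f_0(0)=f_2(0)=0,\qquad f_1(0)\neq0.
\end{equation}
This class was singled out by Giraldi, Lissy, Moreau and Pomet \cite{GLMP} because it contains models of magnetic micro-swimmers. They asked which obstructions of the single-input system $(f_0,f_1)$ survive when $u_2$ is switched on. They gave necessary conditions for the first two bad brackets, and proposed the longer ones as a problem.

\medskip

We construct, in finitely many steps, a subspace $N_I$ of $\R^n$ that depends on the range $I$ allowed for $u_2$. If $N_I=\R^n$, the system is locally controllable with smooth controls, and a displacement of size $\delta$ costs $O(\delta^{1/2})$ in $u_1$. If $N_I\neq\R^n$, some displacements are impossible or cost at least a multiple of $\delta^{1/3}$ (Theorem~\ref{thm:alt}). No nondegeneracy is assumed, and the proof extends to any number of controls.

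The same construction gives obstructions that involve no cost (Theorem~\ref{thm:obs}). They contain the sharp form of the first theorem of \cite{GLMP}, and they cover quadratic brackets of all lengths.

One would like to drop the cost from Theorem~\ref{thm:alt} by using finitely many further brackets. Theorem~\ref{thm:flat} shows that this is impossible, even if their number may depend on the system. Agrachev's question therefore has a negative answer.

\medskip

Section~\ref{sec:problem} fixes the definitions and reviews earlier work. The results are stated in Section~\ref{sec:main}, illustrated in Section~\ref{sec:ex} and proved in Section~\ref{sec:proofs}. Section~\ref{sec:concl} says what remains open.

\section{Problem statement}\label{sec:problem}

\subsection{Definitions of local controllability}

Assumption \eqref{eq:hyp} is in force throughout. We fix an equilibrium $(0,(0,\ueq))$ and a number $\alpha\geq0$, and we set
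\[
I=[\ueq-\alpha,\ueq+\alpha],\qquad I_\eps=(\ueq-\alpha-\eps,\ueq+\alpha+\eps).
\]
The successive primitives of $u_1$ that vanish at $t=0$ are denoted by $v_1,v_2,\dots$, and $\|u_1\|_{\W^{-1,\infty}}$ stands for $\|v_1\|_{\Leb^\infty}$.

\begin{dfntn}
System \eqref{eq:sys} is \emph{$\alpha$-STLC} if, for every $\eps>0$, any two states close enough to $0$ can be joined in time $\eps$ with $|u_1|\leq\alpha+\eps$ and $|u_2-\ueq|\leq\alpha+\eps$. It is \emph{STLC} if it is $0$-STLC.
\end{dfntn}

\begin{dfntn}\label{def:W}
Let $m\geq-1$ be an integer. System \eqref{eq:sys} is \emph{$(\W^{m,\infty},\alpha)$-STLC} if, for all $T,\eps>0$, any two states close enough to $0$ can be joined in time $T$ with $\|u_1\|_{\W^{m,\infty}}\leq\eps$ and with $u_2$ measurable and valued in $I_\eps$.
\end{dfntn}

Both notions are taken from \cite{GLMP}, except that there $T=\eps$ in the second one. We let $T$ and $\eps$ vary independently, as in \cite{BM22}. The distinction matters only for case 3 of Theorem~\ref{thm:obs} and for Corollary~\ref{cor:k}.

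\subsection{Known results}

We use the convention $[f,g]=Dg\,f-Df\,g$. Let $R_1(0)$ be the span of the values at $0$ of the brackets of $f_0,f_1,f_2$ in which $f_1$ occurs at most once. The $k$-th \emph{bad bracket} is
\[
B_k=[\ad_{f_0}^{k-1}f_1,\ad_{f_0}^{k}f_1],\qquad k\geq1.
\]
With a single input, each of them is an obstruction. The case of $B_1$ with bounded controls goes back to Sussmann \cite{Su83}.

\begin{prpstn}[Beauchard and Marbach {\cite[Theorem 3]{BM18}}]\label{prop:BM}
If $f_2=0$ and $B_k(0)\notin R_1(0)$, then \eqref{eq:sys} is not $(\W^{2k-3,\infty},0)$-STLC.
\end{prpstn}

For two controls, the reference result is the following.

\begin{prpstn}[{\cite[Theorem 1]{GLMP}}]\label{prop:GLMP}
Assume $B_1(0)\notin R_1(0)$. If some $\beta\in\R$ satisfies
\begin{equation}\label{eq:beta}
B_1(0)+\beta\,[f_1,[f_2,f_1]](0)\in R_1(0),
\end{equation}
then \eqref{eq:sys} is not STLC when $\ueq\neq\beta$. If there is no such $\beta$, then \eqref{eq:sys} is not $\alpha$-STLC, whatever $\ueq$ and $\alpha$.
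\end{prpstn}

The same paper has a second theorem, on $B_2$. Its hypotheses were revised in the journal version, where they involve the definiteness of a quadratic form built from brackets of length five. Our numbered references to \cite{GLMP} are to its first arXiv version.

For general multi-input systems, second-order conditions were given by Basto-Gon\c{c}alves \cite{BG} and by Hirschorn and Lewis \cite{HL}, and Brockett \cite{Br} studied linear systems with quadratic integrators. More recently, Gherdaoui proved a quadratic sufficient condition \cite{Gh1}, and quadratic obstructions of every length \cite{Gh2}. The latter rest on a definiteness assumption that excludes $f_2(0)=0$. Beauchard and Marbach \cite{BM26} split a whole Hall basis into good and bad brackets; their necessary condition requires all the bad brackets but one to vanish at $0$. On Agrachev's question, Jafarpour \cite{Ja} obtained a positive answer for systems whose reachable sets grow at a polynomial rate.

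\section{Main results}\label{sec:main}

For $s\in\R$, set
\[
F_s=f_0+sf_2,\qquad A_s=DF_s(0),\qquad b=f_1(0).
\]
Since $F_s(0)=0$, every vector field $g$ satisfies
\begin{equation}\label{eq:A}
[F_s,g](0)=-A_s\,g(0).
\end{equation}
We call a subspace of $\R^n$ \emph{invariant} if it is stable under all the $A_s$. By \eqref{eq:A} and the Jacobi identity, $R_1(0)$ is the smallest invariant subspace containing $b$.

Let $\cM$ be the vector space with basis the \emph{formal} brackets
\[
M_J=\ad_{f_{j_1}}\cdots\ad_{f_{j_l}}f_1,\qquad J=(j_1,\dots,j_l)\in\{0,2\}^l,\quad |J|=l\geq0.
\]
An element $g$ of $\cM$ defines a vector field, also written $g$, and $R_1(0)=\{g(0):g\in\cM\}$. We denote by $c_j(g)$ the coefficient of $\ad_{f_0}^jf_1$ in $g$, and we put
\[
L_s(g)=[g,[F_s,g]](0).
\]
This vector is quadratic in $g$ and affine in $s$. In particular $B_k(0)=L_0(\ad_{f_0}^{k-1}f_1)$.

\subsection{The second-order alternative}

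For a subspace $H$ of $\cM$, let $N(H)$ be the smallest invariant subspace of $\R^n$ that contains $R_1(0)$ and all the $[g,h](0)$ with $g,h\in H$. Let also
\[
H^\circ=\{g\in H:\ [f_0,g]\in H\text{ and }[f_2,g]\in H\}.
\]
Note that $L_s(g)\in N(H)$ for all $g\in H^\circ$ and $s\in\R$.

\begin{dfntn}
The subspace $H$ is \emph{saturated} if it contains $f_1$ and if, for all $g_1,\dots,g_l\in H$ and $s_1,\dots,s_l\in I$,
\begin{equation}\label{eq:sat}
\sum_{i=1}^lL_{s_i}(g_i)\in N(H)\quad\Longrightarrow\quad g_1,\dots,g_l\in H^\circ.
\end{equation}
The space $\cM$ is saturated, and so is any intersection of saturated spaces. We denote the smallest one by $H_I$ and set $N_I=N(H_I)$.
\end{dfntn}

\begin{rmrk}\label{rk:algo}
To compute $N_I$, start from $H=\R f_1$, and add the $[f_0,g_i]$ and $[f_2,g_i]$ to $H$ whenever the left-hand side of \eqref{eq:sat} holds. These operations only involve the $1$-jets of the $g_i$ and the $2$-jets of $f_0,f_2$ at $0$. They can thus be carried out on $1$-jets, where they stop after at most $n+n^2$ enlargements.
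\end{rmrk}

\begin{thrm}\label{thm:alt}
Consider system \eqref{eq:sys} under assumption \eqref{eq:hyp}.
\begin{enumerate}[label=\arabic*.]
\item Assume $N_I=\R^n$, and let $T,\eps>0$. There exist a smooth function $u_2:[0,T]\to I_\eps$, a finite-dimensional space $\mathcal U\subset C_c^\infty(0,T)$ and $C>0$ such that any two states $z_0,z_1$ close enough to $0$ are joined in time $T$ by a control $(u_1,u_2)$ with
\[
u_1\in\mathcal U,\qquad\|u_1\|_{\Leb^\infty}\leq C(|z_0|+|z_1|)^{1/2}.
\]
In particular, the system is $\alpha$-STLC, and $(\W^{m,\infty},\alpha)$-STLC for all $m$.
\item Assume $N_I\neq\R^n$. There exist $C,\eps_0>0$ and a smooth function $\Psi$, with $\Psi(0)=0$, $d\Psi(0)\neq0$ and $N_I\subset\ker d\Psi(0)$, such that
\begin{equation}\label{eq:cubic}
\Psi(z(T))\geq-C\|v_1\|_{\Leb^3}^3
\end{equation}
whenever $z(0)=0$, $T\leq\eps_0$, $\|v_1\|_{\Leb^\infty}\leq\eps_0$ and $u_2$ is valued in $I_{\eps_0}$.
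\end{enumerate}
\end{thrm}

In case 2, take $e$ with $d\Psi(0)e<0$. Reaching $\delta e$ for small $\delta>0$ requires $\|u_1\|_{\W^{-1,\infty}}\geq c\,\delta^{1/3}$. Hence, for every $m\geq-1$, \emph{the condition $N_I=\R^n$ is necessary and sufficient for $(\W^{m,\infty},\alpha)$-STLC with a square-root cost}.

\begin{rmrk}
For a system $\dot x=A_{u_2}x+u_1b$, $\dot y=C_{u_2}y+Q_{u_2}(x)$, with $Q_s$ quadratic and $R_1(0)=\{y=0\}$, the cost can be omitted from this equivalence. Indeed, if $u_1$ leads from $0$ to $(0,y_1)$, then $\lambda u_1$ leads to $(0,\lambda^2y_1)$. Letting $\lambda\to0$ in \eqref{eq:cubic} gives $d\Psi(0)(0,y_1)\geq0$.
\end{rmrk}

\subsection{Obstructions coming from the bad brackets}

\begin{thrm}\label{thm:obs}
Consider system \eqref{eq:sys} under assumption \eqref{eq:hyp}.
\begin{enumerate}[label=\arabic*.]
\item If $L_s(f_1)\notin R_1(0)$ for all $s\in I$, the system is not $(\W^{-1,\infty},\alpha)$-STLC.
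\item If $L_s([F_s,f_1])\notin N_I$ for all $s\in I$, the system is not $(\W^{1,\infty},\alpha)$-STLC.
\item Let $k\geq1$. If $c_{k-1}$ vanishes on $H^\circ$ for some saturated space $H$, the system is not $(\W^{2k-3,\infty},\alpha)$-STLC.
\end{enumerate}
In cases 1 and 2, the property in Definition~\ref{def:W} fails for all small enough $T$ and $\eps$.
\end{thrm}

For $\ueq=\alpha=0$, case 2 says that $(\W^{1,\infty},0)$-STLC implies $B_2(0)\in N_{\{0\}}$, with no assumption on the other brackets. If $R_1(0)$ is a hyperplane that does not contain $B_2(0)$, the system is therefore $(\W^{1,\infty},0)$-STLC \emph{if and only if} $N_{\{0\}}=\R^n$.

For the first bracket, we obtain the sharp form of Proposition~\ref{prop:GLMP}.

\begin{crllr}\label{cor:1}
Assume $B_1(0)\notin R_1(0)$. Let $\alpha^*=|\beta-\ueq|$ if \eqref{eq:beta} has a solution $\beta$, and $\alpha^*=+\infty$ otherwise.
\begin{enumerate}[label=\arabic*.]
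\item If $\alpha<\alpha^*$, the system is neither $\alpha$-STLC nor $(\W^{-1,\infty},\alpha)$-STLC.
\item If $\alpha\geq\alpha^*$, then $B_1(0)\in N_I$. If moreover no proper invariant subspace contains both $R_1(0)$ and $B_1(0)$, the system is $\alpha$-STLC, and $(\W^{m,\infty},\alpha)$-STLC for all $m$.
\end{enumerate}
\end{crllr}

For bounded $u_1$, the first assertion can also be extracted from the estimates that prove Proposition~\ref{prop:GLMP} in \cite{GLMP}. For the longer brackets, here are two explicit instances of case 3.

\begin{crllr}\label{cor:k}
Let $k\geq1$. Each of the following conditions prevents $(\W^{2k-3,\infty},\alpha)$-STLC.
\begin{enumerate}[label=\arabic*.]
\item $B_k(0)$ is not in the space $N'$ spanned by $R_1(0)$ and by the values at $0$ of the brackets that contain $f_1$ exactly twice and $f_2$ at least once.
\item Some linear form $\varphi$ vanishes on $N(\Span\{M_J:|J|\leq k-1\})$ and is such that, for both endpoints $s$ of $I$, the quadratic form $\varphi\circ L_s$ is positive definite on $\Span\{M_J:|J|=k-1\}$.
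\end{enumerate}
\end{crllr}

The first condition does not involve $\alpha$. For $f_2=0$ it gives back Proposition~\ref{prop:BM}, in which the exponent $2k-3$ is optimal \cite{BM18,BM22}.

\subsection{Absence of a criterion of finite order}

Given a polynomial $P$ in $x=(x_0,\dots,x_4)$ with $P(0)=0$, consider on $\R^6$ the system
\begin{equation}\label{eq:P}
\dot x_0=x_1,\quad\dot x_1=x_2,\quad\dot x_2=x_3,\quad\dot x_3=x_4,\quad\dot x_4=u_1,\quad\dot y=P(x).
\end{equation}
It is of type \eqref{eq:sys}--\eqref{eq:hyp}, with $f_2=0$.

\begin{thrm}\label{thm:flat}
There exist polynomials $P$ and $w$, vanishing at $0$, with the following properties.
\begin{enumerate}[label=\arabic*.]
\item System \eqref{eq:P} is STLC.
\item For every integer $p\geq1$ and every $\alpha\geq0$, the system obtained by replacing $P$ with $P+w^{2p}$ is not $\alpha$-STLC.
\item For every $\rho>0$ there is $c>0$ such that, for small $T$, every trajectory of \eqref{eq:P} that starts at $0$ with $|u_1|\leq\rho$ and has $x(T)=0$ satisfies $y(T)\geq-e^{-c/T}$.
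\end{enumerate}
\end{thrm}

The polynomials $P$ and $P+w^{2p}$ agree at $0$ up to order $2p-1$. So no finite Taylor expansion guarantees the controllability of \eqref{eq:P}, and neither do the values at $0$ of finitely many brackets. Agrachev's question is phrased for finite families of vector fields; Remark~\ref{rk:bang} transfers the example to that setting.

\section{Illustrating examples and applications}\label{sec:ex}

\subsection{The first bracket: micro-swimmers}

For the two-link and three-link magnetic swimmers with generic parameters, $R_1(0)$ is a hyperplane that contains neither $B_1(0)$ nor $[f_1,[f_2,f_1]](0)$; see \cite[Section 4.1.3]{GLMP}. They are STLC when the parallel magnetic field $\ueq$ equals $\beta$ \cite{Mo}, and only then \cite{GLMP}. By Corollary~\ref{cor:1}, they are $\alpha$-STLC exactly when $\alpha\geq|\beta-\ueq|$. In that case Theorem~\ref{thm:alt} adds that the parallel field can be chosen independently of the initial and final states, and the transverse field small in any $C^m$ norm.

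\subsection{Examples for the second bracket}

\begin{xmpl}
Consider $\dot x_1=u_1$, $\dot x_2=x_1$, $\dot y=x_2^2+u_2x_1x_2$, with $\ueq=\alpha=0$. Here $R_1(0)=\{y=0\}$, $L_s(f_1)=0$ for all $s$, and $B_2(0)=-2\partial_y$. Thus $H_I$ contains $[f_0,f_1]=-\partial_{x_2}$ and $[f_2,f_1]=-x_2\partial_y$, whose bracket is $\partial_y$. So $N_I=\R^3$, and the system is $(\W^{m,\infty},0)$-STLC for all $m$.

This system meets the hypotheses of Theorem 2 in the first arXiv version of \cite{GLMP}. That statement therefore needs an additional assumption on $[[f_0,f_1],[f_2,f_1]]$.
\end{xmpl}

\begin{xmpl}
Let $\gamma\in\R$, let $h(z)=O(|z|^3)$ be analytic, and consider
\[
\dot x_1=u_1,\quad\dot x_2=x_1,\quad\dot x_3=u_2x_1,\quad\dot x_4=x_3,\quad\dot y=x_2^2+\gamma x_2x_4+x_4^2+h(z).
\]
We claim that, whatever $h$, $\ueq$ and $\alpha$, this system is $(\W^{1,\infty},\alpha)$-STLC if and only if $|\gamma|>2$.

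We have $R_1(0)=\{y=0\}$, and we compute with $1$-jets. Since $L_s(f_1)=0$, the space $H_I$ contains $\partial_{x_2}$ and $\partial_{x_3}$. Since $L_s(\partial_{x_3})=0$, it also contains $\partial_{x_4}$. Now
\[
L_s(a\,\partial_{x_2}+a'\partial_{x_4})=-2(a^2+\gamma aa'+a'^2)\,\partial_y.
\]
If $|\gamma|>2$, two nonzero vectors of this form add up to $0$, so $\partial_y\in N_I$ by \eqref{eq:sat} and Theorem~\ref{thm:alt} applies. If $|\gamma|\leq2$, then $\dot y\geq0$ when $h=0$, so $N_I=\{y=0\}$ by Theorem~\ref{thm:alt}. By Remark~\ref{rk:algo}, $N_I$ does not depend on $h$. As $L_s([F_s,f_1])=-2\partial_y$, case 2 of Theorem~\ref{thm:obs} applies. The brackets of length at most five do not see $\gamma$ at $0$, so they could not decide this example.
\end{xmpl}

\subsection{An example for the third bracket}

The following observation will be used twice.

\begin{rmrk}\label{rk:loop}
Let $z=(x,y)$ with $y\in\R$ and $\dot y=P(x)$. Suppose that $x$ obeys a system of type \eqref{eq:sys}--\eqref{eq:hyp} for which $R_1(0)$ is the whole space. Call \emph{loop} a control that steers $x$ from $0$ to $0$, with $u_1$ extended by zero. Suppose that the increments of $y$ along arbitrarily short and small loops fill a neighbourhood of $0$. Then the system is locally controllable for the same norm. Indeed, Theorem~\ref{thm:alt} steers $x$ to $0$ and from $0$ to its target, with small changes of $y$, and a loop inserted in between adjusts $y$.
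\end{rmrk}

\begin{xmpl}\label{ex:three}
Case 2 of Theorem~\ref{thm:obs} does not extend word for word to $B_3$. Take $\ueq=\alpha=0$ and
\[
\dot x_1=u_1,\quad\dot x_2=x_1,\quad\dot x_3=x_2+u_2x_1,\quad\dot y=x_3^2+x_1^3.
\]
As above, $N_I=\{y=0\}$, and $B_3(0)=-2\partial_y\notin N_I$. Yet the system is $(\W^{3,\infty},0)$-STLC.

Let $\psi(\sigma)=\sigma^5(1-\sigma)^6$. One has $\int_0^1\psi'^3>0$, and the only critical point of $\psi$ in $(0,1)$ is $5/11$, which is nondegenerate. For small $\tau>0$, let $K=\{|\sigma-5/11|\leq\sqrt\tau\}$. Define $\nu=-\psi/\psi'$ outside $K$, and $\nu=-\operatorname{sign}(\psi')\int_K\psi\big/\int_K|\psi'|$ on $K$. Then $\nu=O(\tau^{-1/2})$, while $\psi+\nu\psi'$ is $O(1)$, is supported in $K$ and has zero integral.

On $[0,\tau]$, take $u_1=a\tau^{-2}\psi''(t/\tau)$ and $u_2=\tau\nu(t/\tau)$, with $|a|\leq\tau^6$. Then $\|u_1\|_{\W^{3,\infty}}=O(\tau)$, $u_2=O(\sqrt\tau)$ and $\dot x_3=a(\psi+\nu\psi')(t/\tau)$. This is a loop, and
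\[
y(\tau)=a^3\tau^{-2}\int_0^1\psi'^3+O(a^2\tau^{9/2}).
\]
For $a=\pm\tau^6$ the first term dominates, so $y(\tau)$ takes both signs. We conclude by continuity in $a$ and Remark~\ref{rk:loop}.
\end{xmpl}

\section{Proofs of the theorems}\label{sec:proofs}

We write $X=R_1(0)$. The letters $c$ and $C$ denote positive constants that may change from line to line. For $z(0)=0$ and bounded $T$ and $u_2$, Taylor's formula and Gronwall's lemma give
\begin{equation}\label{eq:exp}
z(T)=x(T)+y(T)+O(\|u_1\|_{\Leb^1}^3),
\end{equation}
where $x(t)\in X$ and $y(t)\in\R^n$ start from $0$ and solve
\begin{align}
\dot x&=A_{u_2}x+u_1b,\label{eq:x}\\
\dot y&=A_{u_2}y+\tfrac12D^2F_{u_2}(0)(x,x)+u_1Df_1(0)x.\label{eq:y}
\end{align}

\subsection{Proof of Theorem \ref{thm:alt}, case 1}

We apply to \eqref{eq:x}--\eqref{eq:y} the saturation technique of Jurdjevic and Kupka \cite{JK}. Versions of Step 2 below also appear in \cite{Ag24,BP}. Fix $T,\eps>0$.

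\medskip\noindent\emph{Step 1: the model.}
Let a bar denote the class in $Y=\R^n/X$. On $X\times Y$, define for $s\in\R$ and $g\in\cM$ the vector fields
\[
\hat F_s=\Bigl(A_sx,\ \overline{A_sy+\tfrac12D^2F_s(0)(x,x)}\Bigr),\qquad\hat g=\bigl(g(0),\ \overline{Dg(0)x}\bigr).
\]
The pair $(x,\bar y)$ follows the field $\hat F_{u_2}+u_1\hat f_1$. We call this system the \emph{model}. A direct computation gives
\begin{equation}\label{eq:hat}
[\hat F_s,\hat g]=\widehat{[F_s,g]},\qquad[\hat g,\hat h]=\bigl(0,\overline{[g,h](0)}\bigr).
\end{equation}
Let $\mathfrak g$ be the space of fields $(a,\ell(x))$ with $a\in X$ and $\ell:X\to Y$ affine. It is stable under $\ad_{\hat F_s}$. The bracket of two of its elements is a constant field in $\{0\}\times Y$, and such fields commute with $\mathfrak g$.

\medskip\noindent\emph{Step 2: motions that take no time.}
The flows of the model lie in the finite-dimensional Lie group $\Gamma$ of maps $(x,\bar y)\mapsto(Ux+a,U'\bar y+Q(x))$, where $U,U'$ are linear and invertible and $Q$ is a polynomial of degree at most $2$. For $t\geq0$, let $\Gamma_t$ be the set of limits in $\Gamma$ of flows of the model, with $u_2$ valued in $I_\eps$, whose durations have upper limit at most $t$.

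These sets are closed, $\Gamma_t\Gamma_{t'}\subset\Gamma_{t+t'}$, and $\Gamma_0=\bigcap_{t>0}\Gamma_t$. By Trotter's formula,
\[
\mathfrak w=\{\xi:\ e^{\theta\xi}\in\Gamma_0\text{ for all }\theta\geq0\}
\]
is a convex cone. The space $\mathfrak e=\mathfrak w\cap(-\mathfrak w)$ is the Lie algebra of the closed subgroup $\Gamma_0\cap\Gamma_0^{-1}$. It contains $\hat f_1$, because $\exp(t\hat F_s+\theta\hat f_1)\in\Gamma_t$ for $t>0$, $\theta\in\R$ and $s\in I_\eps$. We need three facts.
\begin{enumerate}[label=(\alph*)]
\item If a finite sum of elements of $\mathfrak w$ lies in $\mathfrak e$, so does each term.
\item If $\xi\in\mathfrak e\cap\mathfrak g$ and $s\in I_\eps$, then $[\xi,[\xi,\hat F_s]]\in\mathfrak w$.
\item If moreover $[\xi,[\xi,\hat F_s]]\in\mathfrak e$, then $[\xi,\hat F_s]\in\mathfrak e$.
\end{enumerate}
Fact (a) holds in any convex cone. For all $\lambda\in\R$ and $t>0$,
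\[
e^{-\lambda\xi}\circ e^{t\hat F_s}\circ e^{\lambda\xi}=\exp t\Bigl(\hat F_s+\lambda[\xi,\hat F_s]+\frac{\lambda^2}2[\xi,[\xi,\hat F_s]]\Bigr)\in\Gamma_t.
\]
Taking $t=2\theta/\lambda^2$ and $\lambda\to\infty$ gives (b). Under the assumption of (c), Trotter's formula removes the last term, so that $\exp t(\hat F_s+\lambda[\xi,\hat F_s])\in\Gamma_t$. Taking $t=\theta/|\lambda|$ and $\lambda\to\pm\infty$ gives (c).

\medskip\noindent\emph{Step 3: approximate controllability of the model.}
Set
\[
H=\{g\in\cM:\hat g\in\mathfrak e\},\qquad N^*=\{a\in\R^n:(0,\bar a)\in\mathfrak e\}.
\]
The space $N^*$ contains $X$, and it contains $[g,h](0)$ for $g,h\in H$ by \eqref{eq:hat}. It is invariant, by (c) applied to $\xi=(0,\bar a)$. Hence $N(H)\subset N^*$.

We claim that $H$ is saturated. Suppose $\sum_iL_{s_i}(g_i)\in N(H)$, with $g_i\in H$ and $s_i\in I$. By (b), the field
\[
\kappa_i(s)=[\hat g_i,[\hat g_i,\hat F_s]]=-\bigl(0,\overline{L_s(g_i)}\bigr)
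\]
lies in $\mathfrak w$ for all $s\in I_\eps$. By (a), each $\kappa_i(s_i)$ lies in $\mathfrak e$. It is the mean of the two fields $\kappa_i(s_i\pm\eps/2)$, so these lie in $\mathfrak e$ as well. By (c), $[\hat g_i,\hat F_s]\in\mathfrak e$ for two values of $s$, hence for all $s$. This means that $g_i\in H^\circ$, and proves the claim.

Consequently $N^*\supset N(H)\supset N_I=\R^n$. Then \eqref{eq:sat} gives $H^\circ=H$, so $H=\cM$. Composing a flow $e^{\hat g}$ with a translation along $Y$, we see that $\Gamma_0$ sends the origin to every point of $X\times Y$.

Call a control \emph{admissible} if it is smooth, equals $(0,\ueq)$ near the ends of its time interval, and has $u_2$ valued in $I_\eps$. One can wait at the origin, and the endpoint depends continuously on the control in $\Leb^1$. Therefore, in any given time, admissible controls steer the model from the origin to a dense set of points.

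\medskip\noindent\emph{Step 4: exact controllability.}
Let $(e_1,\dots,e_n)$ be an orthonormal basis of $\R^n$ whose first $d$ vectors span $X$, and let $\tau>0$ be small. Over a time $O(\tau)$, the resolvent of $A_{u_2}$ is $\mathrm{Id}+O(\tau)$, uniformly in $u_2$, and it preserves $X$.

For each $i\leq d$, choose an admissible control of duration $\tau/d$ that brings $x$ within $\tau$ of $e_i$. Concatenate these controls, multiplying $u_1$ by $a_i$ on the $i$-th piece. Then $x(\tau)=\sum_ia_i(e_i+O(\tau))$. For small $\tau$ we thus obtain a \emph{corrector}: a family of controls of duration $\tau$, with $u_2$ fixed, that steers $x$ from $0$ to any prescribed point of $X$, with $u_1$ linear in that point.

For each $i>d$ and each sign, steer the model in time $\tau$ very close to $(0,\pm\bar e_i)$, then use the corrector to bring $x$ exactly to $0$. The correcting $u_1$ is as small as we wish. This gives an admissible control of duration $2\tau$, the loop $(i,\pm)$, at the end of which $x=0$ and $y=\pm e_i+O(\tau)$ modulo $X$.

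On $[0,T]$, we first apply $(0,\ueq)$, then all the loops, and finally the corrector. This fixes $u_2$. For $\zeta=\sum_i\zeta_ie_i$, put $\zeta_i^\pm=\max(\pm\zeta_i,0)$ and multiply $u_1$ by $(\zeta_i^\pm)^{1/2}$ on the loop $(i,\pm)$. With $u_1=0$ on the last piece, we would get $x(T)=0$ and
\[
y(T)=y^\zeta:=\sum_{i>d,\ \pm}\zeta_i^\pm y_i^\pm,
\]
for fixed vectors $y_i^\pm$ equal to $\pm e_i+O(\tau)$ modulo $X$. We use the last piece to make $x(T)$ equal to the orthogonal projection of $\zeta-y^\zeta$ on $X$. This changes $y(T)$ by $O(|\zeta|^2)$.

The resulting $u_1$ is continuous in $\zeta$, lies in a fixed finite-dimensional subspace of $C_c^\infty(0,T)$, and is $O(|\zeta|^{1/2})$. Fix $\tau$ so small that $\dist(\zeta-y^\zeta,X)\leq|\zeta|/4$. Let $G(\zeta)$ be the state of \eqref{eq:sys} at time $T$, starting from $z_0$. By \eqref{eq:exp} and Lipschitz dependence on the initial state,
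\[
|G(\zeta)-\zeta|\leq\tfrac14|\zeta|+C|\zeta|^{3/2}+C|z_0|\leq\tfrac12|\zeta|+C|z_0|
\]
for small $\zeta$ and $z_0$. So the continuous map $\zeta\mapsto\zeta-G(\zeta)+z_1$ sends the closed ball of radius $2(C|z_0|+|z_1|)$ into itself. Brouwer's theorem gives a point $\zeta$ of this ball with $G(\zeta)=z_1$. \qed

\subsection{Proof of Theorem \ref{thm:alt}, case 2}

We prove a stronger estimate, which will also give Theorem~\ref{thm:obs}. The idea is that, modulo $N(H)$, a saturated space satisfies conditions of Goh and Legendre type \cite{Goh}.

Let $H$ be any saturated space with $N:=N(H)\neq\R^n$, and put
\[
V=\{g(0):g\in H\},\qquad V^\circ=\{g(0):g\in H^\circ\}.
\]
Then $V^\circ\subset V\subset X$ and $b\in V$. By \eqref{eq:A}, $A_sV^\circ\subset V$ for all $s$.

\begin{prpstn}\label{prop:drift}
There exist $c,C,\eps_0>0$ and a smooth function $\Psi$, with $\Psi(0)=0$, $d\Psi(0)\neq0$ and $N\subset\ker d\Psi(0)$, such that
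\begin{equation}\label{eq:drift}
\Psi(z(T))\geq c\,\|\dist(x,V^\circ)\|_{\Leb^2}^2-C\|v_1\|_{\Leb^3}^3
\end{equation}
whenever $z(0)=0$, $T\leq\eps_0$, $\|v_1\|_{\Leb^\infty}\leq\eps_0$ and $u_2$ is valued in $I_{\eps_0}$. Here $x$ is the solution of \eqref{eq:x}.
\end{prpstn}

Case 2 of Theorem~\ref{thm:alt} follows by taking $H=H_I$. For the proof, we make a change of coordinates tangent to the identity so that $f_1\equiv b$ near $0$. Let $\pi:\R^n\to\R^n/N$ be the projection, and let $C_s$ be the map induced by $A_s$ on $\R^n/N$.

\begin{lmm}\label{lem:zero}
Let $g\in H$. If $g(0)\in V^\circ$, then $g\in H^\circ$. If $g(0)=0$, then $Dg(0)X\subset N$.
\end{lmm}

\begin{proof}
Let $Z=\{g\in H:g(0)=0\}$. For $g\in Z$, both $g$ and $[F_s,g]$ vanish at $0$, so $L_s(g)=0$. By \eqref{eq:sat}, $Z\subset H^\circ$, which gives the first assertion. It also follows that $Z$ is stable under $\ad_{f_0}$ and $\ad_{f_2}$. From the identity
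\[
[g,[f_j,M_J]]=[f_j,[g,M_J]]-[[f_j,g],M_J]
\]
and the invariance of $N$, induction on $|J|$ gives $[g,M_J](0)\in N$ for all $g\in Z$ and all $J$. Finally, $[g,M_J](0)=-Dg(0)M_J(0)$, and the $M_J(0)$ span $X$.
\end{proof}

\begin{lmm}\label{lem:Phi}
There exist a polynomial map $\Phi:\R^n\to\R^n/N$, with $\Phi(0)=0$ and $D\Phi(0)=\pi$, and symmetric bilinear maps $q_s$, affine in $s$, such that
\begin{gather}
f_1\Phi=0,\qquad F_s\Phi(z)=C_s\Phi(z)+q_s(z,z)+O(|z|^3),\label{eq:Phi}\\
q_s(V^\circ,X)=0,\qquad 2q_s(g(0),g(0))=-\pi L_s(g)\quad\text{for }g\in H.\label{eq:q}
\end{gather}
Here vector fields act on $\Phi$ as derivations.
\end{lmm}

\begin{proof}
By Lemma~\ref{lem:zero}, the formula $S(g(0),a)=\pi Dg(0)a$, for $g\in H$ and $a\in X$, defines a bilinear map on $V\times X$. It is symmetric on $V\times V$ because $\pi[g,h](0)=0$ for $g,h\in H$. Also $S(b,\cdot)=0$, because $f_1$ is constant.

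Take a basis of $\R^n$ adapted to $\R b\subset V\subset X$. Extend $S$ to a symmetric bilinear map on $\R^n$ by setting to zero the entries that are not already prescribed. We still have $S(b,\cdot)=0$. Let $\Phi(z)=\pi z-\frac12S(z,z)$.

Then $f_1\Phi=0$. The map $F_s\Phi-C_s\Phi$ has no constant or linear term, and its quadratic term defines $q_s$. For $g\in H$, we have $g\Phi(z)=\pi g(z)-S(z,g(z))$, so
\begin{equation}\label{eq:gPhi}
D(g\Phi)(0)=0\quad\text{on }X.
\end{equation}
As $X$ is invariant, $D(F_sg\Phi)(0)=D(g\Phi)(0)A_s$ vanishes on $X$ too. Applying $g$ to the expansion in \eqref{eq:Phi}, we obtain
\[
D([F_s,g]\Phi)(0)\,a=-2q_s(g(0),a)\qquad(g\in H,\ a\in X).
\]
If $g\in H^\circ$, the left-hand side is zero by \eqref{eq:gPhi} applied to $[F_s,g]$. This is the first part of \eqref{eq:q}. The second part follows from
\[
\pi L_s(g)=D([F_s,g]\Phi)(0)\,g(0)-D(g\Phi)(0)\,[F_s,g](0),
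\]
where the last term is zero by \eqref{eq:gPhi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:drift}]
Consider the compact set
\[
K=\{q_s(a,a):\ s\in I,\ a\in V,\ a\perp V^\circ,\ |a|=1\}.
\]
Its convex hull does not contain $0$. Otherwise \eqref{eq:q} would give a relation $\sum_iL_{s_i}(g_i)\in N$ with $g_i\in H\setminus H^\circ$, against \eqref{eq:sat}. So some nonzero linear form $\varphi$ on $\R^n/N$ is positive on $K$. If $K$ is empty, any nonzero $\varphi$ will do.

Split $a\in X$ orthogonally along $V^\circ\subset V\subset X$. The component in $V^\circ$ does not contribute to $q_s(a,a)$, by \eqref{eq:q}. By continuity and Young's inequality,
\begin{equation}\label{eq:coer}
\tilde\varphi\,q_s(a,a)\geq c\,\dist(a,V^\circ)^2-C\dist(a,V)^2\qquad(a\in X)
\end{equation}
for all $\tilde\varphi$ close to $\varphi$ and all $s\in I_{\eps_0}$, if $\eps_0$ is small.

The last term is harmless in small time. Since $b\in V$ and $A_sV^\circ\subset V$, the class of $x(t)$ modulo $V$ has a derivative bounded by $C\dist(x(t),V^\circ)$. Hence
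\begin{equation}\label{eq:poinc}
\|\dist(x,V)\|_{\Leb^2}\leq CT\,\|\dist(x,V^\circ)\|_{\Leb^2}.
\end{equation}

Next, since $f_1\equiv b$, Gronwall's lemma shows that $z$ stays near $0$ and that
\begin{equation}\label{eq:gron}
|z(t)-v_1(t)b|+|x(t)-v_1(t)b|\leq C\|v_1\|_{\Leb^1},\qquad|z(t)-x(t)|\leq C\|z\|_{\Leb^2}^2.
\end{equation}
By H\"older's inequality, it follows that
\[
\int_0^T\Bigl(|z|^3+|q_{u_2}(z,z)-q_{u_2}(x,x)|\Bigr)\,dt\leq C\|v_1\|_{\Leb^3}^3.
\]

Let $\Psi=\varphi\circ\Phi$. Let $\varphi_t$ solve $\dot\varphi_t=-\varphi_tC_{u_2(t)}$ with $\varphi_T=\varphi$, so that $\varphi_t=\varphi+O(T)$. Integrating the derivative of $\varphi_t\Phi(z(t))$ with the help of \eqref{eq:Phi}, we find
\[
\Psi(z(T))\geq\int_0^T\varphi_t\,q_{u_2}(x,x)\,dt-C\|v_1\|_{\Leb^3}^3.
\]
For small $T$, \eqref{eq:coer} and \eqref{eq:poinc} now give \eqref{eq:drift}.
\end{proof}

\begin{rmrk}[Any number of controls]
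After an affine change of controls, any control-affine system at an equilibrium reads $\dot z=F_s(z)+\sum_{i=1}^mu_ig_i(z)$, where $F_s(0)=0$ and $F_s$ is affine in a control $s\in\R^r$. Let $I\subset\R^r$ be compact and convex, and let $I_\eps$ be its open $\eps$-neighbourhood. Generate $\cM$ from all the $g_i$, and require saturated spaces to contain them. Then Theorem~\ref{thm:alt} holds, with $\|u\|_{\Leb^1}$ in place of both norms of $v_1$.

The proof changes in two places. In Step 3 of case 1, one moves $s_i$ by $\pm\eps/2$ along each axis of $\R^r$. In case 2, the $g_i$ are not straightened, and \eqref{eq:gron} is replaced by $|z|+|x|\leq C\|u\|_{\Leb^1}$ and $|z-x|\leq C\|u\|_{\Leb^1}^2$. The terms $g_i\Phi(z)$ no longer vanish, but they are $O(|z-x|+|z|^2)$ by \eqref{eq:gPhi}, so they contribute $O(\|u\|_{\Leb^1}^3)$.
\end{rmrk}

\subsection{Proof of Theorem \ref{thm:obs} and of its corollaries}

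As in \cite{BM18}, we absorb the cubic term of \eqref{eq:drift} by interpolation. In each case we obtain $\Psi(z(T))\geq-C|z(T)|^3$. Since $d\Psi(0)\neq0$, the states reached from $0$ then do not fill a neighbourhood of $0$.

\medskip\noindent\emph{Case 3.}
We have $N(H)\neq\R^n$, since otherwise \eqref{eq:sat} would give $H^\circ=H=\cM$. So Proposition~\ref{prop:drift} applies. The extended state $\tilde x=(x,v_1,\dots,v_k)$ solves $\dot{\tilde x}=\tilde A_{u_2}\tilde x+u_1\tilde b$, where
\[
\tilde A_s(a,a_1,\dots,a_k)=(A_sa,0,a_1,\dots,a_{k-1}),\qquad\tilde b=(b,1,0,\dots,0).
\]
The linear map
\[
\iota(g)=\bigl(g(0),c_0(g),-c_1(g),\dots,(-1)^{k-1}c_{k-1}(g)\bigr)
\]
satisfies $\iota(f_1)=\tilde b$ and $\iota([F_s,g])=-\tilde A_s\iota(g)$. Hence \eqref{eq:poinc} also holds for $\tilde x$ and the spaces $\tilde V=\iota(H)$ and $\tilde V^\circ=\iota(H^\circ)$.

By Lemma~\ref{lem:zero}, an element of $\tilde V$ whose first component lies in $V^\circ$ belongs to $\tilde V^\circ$. As the dimension is finite, this gives
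\[
\dist(\tilde x,\tilde V^\circ)\leq C\bigl(\dist(x,V^\circ)+\dist(\tilde x,\tilde V)\bigr).
\]
By assumption, the last coordinate vanishes on $\tilde V^\circ$. So, for small $T$,
\[
\|v_k\|_{\Leb^2}\leq\|\dist(\tilde x,\tilde V^\circ)\|_{\Leb^2}\leq C\|\dist(x,V^\circ)\|_{\Leb^2}.
\]
Finally,
\begin{equation}\label{eq:GN}
\|v_1\|_{\Leb^3}^3\leq C_T\,\|u_1\|_{\W^{2k-3,\infty}}\|v_k\|_{\Leb^2}^2.
\end{equation}
For $k=1$ this is clear, with $C_T=1$. For $k\geq2$ it is the Gagliardo--Nirenberg inequality \cite{Ni}, $\|\phi^{(k-1)}\|_{\Leb^3}^3\leq C_T\|\phi\|_{\W^{3k-3,\infty}}\|\phi\|_{\Leb^2}^2$ on $(0,T)$, applied to $\phi=v_k$. For fixed small $T$, \eqref{eq:drift} thus gives $\Psi(z(T))\geq0$ as soon as $\|u_1\|_{\W^{2k-3,\infty}}$ is small enough.

\medskip\noindent\emph{Case 1.}
Take $H=\R f_1$, so that $H^\circ=\{0\}$ and $N(H)=X$. A sum $\sum_iL_{s_i}(a_if_1)$ with $s_i\in I$ equals $(\sum_ia_i^2)L_s(f_1)$ for some $s\in I$. It lies in $X$ only if all the $a_i$ vanish. So $H$ is saturated, and case 3 applies with $k=1$. The smallness threshold does not depend on $T$, because $C_T=1$ in \eqref{eq:GN}.

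\medskip\noindent\emph{Case 2.}
Take $H=H_I$; the assumption implies $N_I\neq\R^n$. If $f_1\notin H^\circ$, then \eqref{eq:sat} shows that case 1 applies, and we are done. So suppose $b\in V^\circ$.

For $s\in I$, the bracket $[F_s,f_1]$ lies in $H$. It does not lie in $H^\circ$, since $L_s([F_s,f_1])\notin N_I$. By Lemma~\ref{lem:zero}, the segment $\{A_sb:s\in I\}$ does not meet $V^\circ$. After reducing $\eps_0$, we can choose a linear form $\ell$ that vanishes on $V^\circ$ and satisfies $\ell(A_sb)\geq1$ for $s\in I_{\eps_0}$. The function $h=\ell(x)$ satisfies $|h|\leq C\dist(x,V^\circ)$ and
\[
\dot h=v_1\,\ell(A_{u_2}b)+\ell\bigl(A_{u_2}(x-v_1b)\bigr).
\]
As $u_2$ is only measurable, $h$ is not smooth. We replace \eqref{eq:GN} by a pointwise estimate with a maximal function, in the spirit of \cite{MS}.

Let $\theta=C_0(\|v_1\|_{\Leb^1}+|z(T)|)$. By \eqref{eq:gron}, if the constant $C_0$ is large, both $|v_1(T)|$ and the modulus of the last term of $\dot h$ are at most $\theta/4$. Assume $\|u_1\|_{\W^{1,\infty}}\leq\eps$, and let $t$ be a time at which $\mu:=|v_1(t)|>\theta$. We treat $v_1(t)>0$; the other sign is symmetric.

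Choose $\sigma=\pm1$ with $\sigma u_1(t)\geq0$. By Taylor's formula, $v_1(t+\sigma r)\geq\mu/2$ for $0\leq r\leq\sqrt{\mu/\eps}$, as long as $t+\sigma r\in[0,T]$. Since $v_1(0)=0$ and $|v_1(T)|<\mu/2$, this whole interval lies in $[0,T]$. On it $\dot h\geq\mu/4$, so the mean of $|h|$ there is at least $\frac\mu{16}\sqrt{\mu/\eps}$. Therefore
\[
|v_1(t)|^3\leq256\,\eps\,h^*(t)^2,
\]
where $h^*$ is the uncentred maximal function of $h\mathbf 1_{[0,T]}$. At all other times $|v_1|\leq\theta$. The Hardy--Littlewood inequality $\|h^*\|_{\Leb^2}\leq C\|h\|_{\Leb^2}$ gives
\[
\|v_1\|_{\Leb^3}^3\leq C\eps\|h\|_{\Leb^2}^2+T\theta^3\leq C\eps\|\dist(x,V^\circ)\|_{\Leb^2}^2+CT^3\|v_1\|_{\Leb^3}^3+C|z(T)|^3.
\]
For all small $T$ and $\eps$, \eqref{eq:drift} yields $\Psi(z(T))\geq-C|z(T)|^3$. \qed

\begin{proof}[Proof of Corollary \ref{cor:1}]
We have $L_s(f_1)=B_1(0)+s[f_1,[f_2,f_1]](0)$, which lies in $R_1(0)$ only for $s=\beta$. If $\alpha<\alpha^*$, case 1 of Theorem~\ref{thm:obs} applies. It also excludes $\alpha$-STLC, because $\|v_1\|_{\Leb^\infty}\leq T\|u_1\|_{\Leb^\infty}$. If $\alpha\geq\alpha^*$, then $\beta\in I$ and \eqref{eq:sat} gives $f_1\in H_I^\circ$. Hence $B_1(0)\in N_I$, and we conclude with Theorem~\ref{thm:alt}.
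\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:k}]
In each case we exhibit a saturated space $H$ such that $c_{k-1}$ vanishes on $H^\circ$.

1. The space $N'$ is invariant. We may take $k$ minimal with $B_k(0)\notin N'$, since this strengthens the conclusion. Write $m_i=\ad_{f_0}^if_1$. We have
\[
[f_0,[m_i,m_j]]=[m_{i+1},m_j]+[m_i,m_{j+1}].
\]
By induction on $i+j\leq2k-2$, each $[m_i,m_j](0)$ is congruent modulo $N'$ to $0$ or to some $\pm B_l(0)$ with $l<k$, and so lies in $N'$. Let $H=\{g:c_j(g)=0\text{ for all }j\geq k\}$. Then $H^\circ=H\cap\ker c_{k-1}$ and $N(H)\subset N'$. For $g\in H$, we have $L_s(g)\equiv c_{k-1}(g)^2B_k(0)$ modulo $N'$. This gives \eqref{eq:sat}.

2. Let $H=\Span\{M_J:|J|\leq k-1\}$, so that $H^\circ=\Span\{M_J:|J|\leq k-2\}$. For $g\in H$ and $h\in H^\circ$, the identity $[h,[F_s,g]]=[g,[F_s,h]]+[F_s,[h,g]]$ shows that $L_s(g+h)\equiv L_s(g)$ modulo $N(H)$. Since $L_s$ is affine in $s$, the form $\varphi\circ L_s$ is zero on $H^\circ$ and positive on $H\setminus H^\circ$ for all $s\in I$. This gives \eqref{eq:sat}.
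\end{proof}

\subsection{Proof of Theorem \ref{thm:flat}}

The polynomial $P$ is a square plus a cube. The square forces $x$ to solve approximately a stiff differential equation, along whose solutions the cube is exponentially small but need not vanish.

\medskip\noindent\emph{Step 1: the polynomials.}
By Hermite interpolation, choose $\Theta\in C^4(\R)$ supported in $[-2,2]$, equal to $\sigma$ on $[-1,1]$, and polynomial on each of $[-2,-1]$ and $[1,2]$. For $\tau>0$, the function
\begin{equation}\label{eq:base}
x_0(t)=\tau^6\Theta(t/\tau),\qquad|t|\leq2\tau,
\end{equation}
defines a loop of the chain of integrators in \eqref{eq:P}, with $u_1=O(\tau)$.

On each of the two outer intervals, $\tau^6\Theta(\sigma)$, $\tau^5\Theta'(\sigma)$ and $\tau^4\Theta''(\sigma)$ are three polynomials in the two variables $(\tau,\sigma)$. They are therefore annihilated by some nonzero polynomial in $(x_0,x_1,x_2)$. Since $\Theta''$ is not identically zero on that interval, we may take this polynomial not divisible by $x_2$. Let $w(x_0,x_1,x_2)$ be the product of the two polynomials so obtained. Then
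\begin{equation}\label{eq:w}
w=0\ \text{ along \eqref{eq:base} for }\tau\leq|t|\leq2\tau,\qquad w(x_0,x_1,0)\not\equiv0.
\end{equation}
In particular $w(0)=0$.

Let $\partial=\sum_{i=0}^3x_{i+1}\partial_{x_i}$. On polynomials in $x_0,\dots,x_3$, this is the time derivative along \eqref{eq:P}. Define
\[
Z_\pm=w^3x_3-(\partial w\mp w)\,x_2,\qquad r_\pm=(1+w^2)\,\partial w\pm w.
\]
We have $Z_+-Z_-=2wx_2$. Both $w^3\partial(Z_+-Z_-)$ and $r_+Z_+-r_-Z_-$ are equal to $2w^3x_2\,\partial w+2w^4x_3$. We can thus set
\begin{equation}\label{eq:E}
E=w^3\,\partial Z_+-r_+Z_+=w^3\,\partial Z_--r_-Z_-,
\end{equation}
and finally
\[
P=(w^4E)^2+(w^6Z_+Z_-)^3.
\]

\medskip\noindent\emph{Step 2: proof of assertions 2 and 3.}
Consider a trajectory on $[0,T]$, with $T\leq1$ and $|u_1|\leq\rho$, that starts at $0$ and has $x(T)=0$. Extend $x$ by zero to $\R$. As functions of time, $w$, $r_\pm$, $Z_\pm$ and $w^4E$ vanish outside $[0,T]$, and they are bounded by $\Lambda$ and $\Lambda$-Lipschitz for some $\Lambda=\Lambda(\rho)$. Set
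\[
\delta=\max|w^4E|,\qquad M=\max|w|\leq\Lambda T.
\]
If $M=0$ there is nothing to prove.

Let $t$ be such that $\omega:=|w(t)|>0$. Since $r_+-r_-=2w$, one of the two signs gives $|r_\pm(t)|\geq\omega$. Write $r$ and $Z$ for the functions with that sign. Within a distance $\omega/(2\Lambda)$ of $t$, we have $\omega/2\leq|w|\leq3\omega/2$ and $|r|\geq\omega/2$. On this interval, \eqref{eq:E} reads
\[
\dot Z=\kappa Z+E/w^3,\qquad\kappa=r/w^3,
\]
where $\kappa$ has a constant sign, $|\kappa|\geq4/(27\omega^2)$, and $|E/w^3|\leq\delta(2/\omega)^7$.

We integrate this equation from $t'=t+\operatorname{sign}(\kappa)\,\omega/(2\Lambda)$ to $t$. In that direction the homogeneous solutions decay, so
\[
|Z(t)|\leq\Lambda e^{-c/\omega}+C\delta\,\omega^{-6}.
\]
Hence $|w^6Z_+Z_-|\leq C(\delta+e^{-c/M})$ at all times, with $c,C$ depending only on $\rho$.

On the other hand, the Lipschitz bounds give
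\[
\int_0^T(w^4E)^2\geq\frac{\delta^3}{3\Lambda},\qquad\int_0^Tw^{2p}\geq\frac{M^{2p+1}}{(2p+1)\Lambda}.
\]
For small $T$ we deduce
\[
\int_0^TP\geq\frac{\delta^3}{3\Lambda}-CT\bigl(\delta^3+e^{-3c/M}\bigr)\geq-CTe^{-3c/M}.
\]
Since $M\leq\Lambda T$, this proves assertion 3. Since $e^{-3c/M}\leq C_pM^{2p+1}$, we also get $\int_0^T(P+w^{2p})\geq0$ when $T$ is small in terms of $p$ and $\rho$. The perturbed system then reaches no point $(0,y_1)$ with $y_1<0$. Taking $\rho=\alpha+1$ proves assertion 2.

\medskip\noindent\emph{Step 3: a linear equation.}
Along \eqref{eq:base} and for $|t|\leq\tau$, we have $x_2=x_3=x_4=0$, and $w$ equals the polynomial $\bar w(t)=w(\tau^5t,\tau^5,0)$. By \eqref{eq:w}, $\bar w(\pm\tau)=0$, and $\bar w\not\equiv0$ for all but finitely many $\tau$. Fix such a $\tau$, as small as we wish, and two consecutive zeros $t_1<t_2$ of $\bar w$ in $[-\tau,\tau]$.

Let $\mathcal F$ be the space of smooth functions on $\R$ supported in $[t_1,t_2]$. Let $\varrho$ be one of the polynomials $\bar w'+\bar w$, $\bar w'-\bar w$ and $(1+\bar w^2)\bar w'+\bar w$. We claim that the operator
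\begin{equation}\label{eq:op}
\xi\longmapsto\bar w^3\xi'-\varrho\,\xi
\end{equation}
maps $\mathcal F$ onto $\mathcal F$, and that its kernel in $\mathcal F$ contains a function that is positive on $(t_1,t_2)$.

To see this, fix $t_*\in(t_1,t_2)$ and let $\chi(t)=\exp\int_{t_*}^t\varrho/\bar w^3$ on $(t_1,t_2)$. As $t\to t_i$, we have $\varrho\sim\bar w'$, so $(t-t_i)\varrho/\bar w^3\to+\infty$. Hence, for every $j$, the ratio $\chi(t)/|t-t_i|^j$ increases with $|t-t_i|$ near $t_i$. In particular $\chi=O(|t-t_i|^j)$ for all $j$.

Given $\phi\in\mathcal F$, the function
\[
\xi(t)=\int_{t_*}^t\frac{\chi(t)}{\chi(\sigma)}\,\frac{\phi(\sigma)}{\bar w(\sigma)^3}\,d\sigma
\]
solves $\bar w^3\xi'-\varrho\xi=\phi$. It is also $O(|t-t_i|^j)$ for all $j$. Indeed, in the integral $\chi(t)/\chi(\sigma)\leq C_j|t-t_i|^j/|\sigma-t_i|^j$, and $\phi$ vanishes to infinite order at $t_i$. By the differential equations, all derivatives of $\chi$ and $\xi$ obey the same bounds. So their extensions by zero lie in $\mathcal F$, and the claim is proved.

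\medskip\noindent\emph{Step 4: proof of assertion 1.}
For $\xi_1,\xi_2,\xi_3\in\mathcal F$, to be chosen in turn, take $\Xi_j\in C_c^\infty(-2\tau,2\tau)$ with $\Xi_j''=\xi_j$ on $[-\tau,\tau]$. Consider the loops
\[
x_0(t)=\tau^6\Theta(t/\tau)+\lambda\Xi_1(t)+\lambda^2\Xi_2(t)+\lambda^3\Xi_3(t),
\]
where $\lambda\to0$ and $\tau$ is fixed. For $\tau\leq|t|\leq2\tau$, \eqref{eq:w} gives $w=O(\lambda)$, and so $P=O(\lambda^8)$.

For $|t|\leq\tau$, we have $x_2=\sum_j\lambda^j\xi_j$. Every monomial of $E$ contains one of $x_2,x_3,x_4$. Hence $E$ vanishes at $\lambda=0$, and for $j=1,2,3$ the coefficient of $\lambda^j$ in $E$ has the form $\mathcal L\xi_j+\phi_j$. Here $\phi_1=0$, the function $\phi_j\in\mathcal F$ depends only on $\Xi_1,\dots,\Xi_{j-1}$, and
\[
\mathcal L=\Bigl(\bar w^3\frac d{dt}-(1+\bar w^2)\bar w'-\bar w\Bigr)\Bigl(\bar w^3\frac d{dt}-\bar w'+\bar w\Bigr).
\]

Let $\chi_\pm\in\mathcal F$ be positive on $(t_1,t_2)$ and in the kernel of \eqref{eq:op} for $\varrho=\bar w'\pm\bar w$. Take $\xi_1=\chi_++\nu\chi_-$, with $\nu=\pm1$. The right-hand factor of $\mathcal L$ sends $\xi_1$ to $2\bar w\chi_+$, which the left-hand factor annihilates. So $\mathcal L\xi_1=0$. By Step 3, $\mathcal L$ maps $\mathcal F$ onto itself, so we can choose $\xi_2$ and then $\xi_3$ to obtain $E=O(\lambda^4)$ on $[-\tau,\tau]$. On the same interval,
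\[
Z_+=2\lambda\bar w\chi_++O(\lambda^2),\qquad Z_-=-2\nu\lambda\bar w\chi_-+O(\lambda^2).
\]
The increment of $y$ along the loop is therefore
\[
\int_{-2\tau}^{2\tau}P\,dt=-64\,\nu\,\lambda^6\int_{t_1}^{t_2}\bar w^{24}(\chi_+\chi_-)^3\,dt+O(\lambda^7).
\]
The last integral is positive. For $\nu=\pm1$ and $\lambda$ in any neighbourhood of $0$, these increments fill a neighbourhood of $0$. The loops last $4\tau$, and their controls are $O(\tau)$ once $\lambda$ is small. By Remark~\ref{rk:loop}, system \eqref{eq:P} is STLC. \qed

\begin{rmrk}\label{rk:bang}
In \cite{Ag99}, trajectories switch finitely many times among finitely many vector fields. Take the pair $f_0\pm f_1$ of \eqref{eq:P}. By Step 2, its perturbations are not locally controllable in small time. The pair itself is, by the following standard argument; see \cite[Chapters 5 and 8]{AS} for the theorems used.

Being analytic and STLC, system \eqref{eq:P} satisfies the Lie algebra rank condition near $0$. Let $t>0$. By Krener's theorem, there is a nonempty open set $\Omega$, as close to $0$ as we wish, whose points can be switched to $0$ in time less than $t$. Its points are reached from $0$ in time less than $t$ with $|u_1|\leq1$. By the relaxation theorem, one of them is reached by switching. By Krener's theorem again, a nonempty open subset of $\Omega$ is reached by switching in time less than $2t$. A switching flow that takes one point of this subset to $0$ maps the subset onto a neighbourhood of $0$, which is thus reached in time less than $3t$.
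\end{rmrk}

\section{Conclusion}\label{sec:concl}

For systems \eqref{eq:sys}--\eqref{eq:hyp}, the condition $N_I=\R^n$ plays at second order the role of Kalman's condition at first order. When it fails, the drift estimate \eqref{eq:drift} gives the sharp obstruction for $B_1$, an obstruction for $B_2$ with no side assumption, and obstructions for all the $B_k$. By Theorem~\ref{thm:flat}, no test of finite order recognizes every locally controllable system of the class.

We have not determined exactly when the drift beats the cubic terms for $k\geq3$. Case 3 of Theorem~\ref{thm:obs} is a sufficient condition for this, and Example~\ref{ex:three} shows that the weaker assumption $B_k(0)\notin N_I$ is not. We also do not know the smallest dimension in which the phenomenon of Theorem~\ref{thm:flat} occurs.

\end{document}
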